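# Closed streamlines of smooth steady Euler flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth steady Euler flow on a compact oriented 3-manifold has a zero or a closed streamline, unless the manifold is $T^2\times[0,1]$ or a torus bundle whose monodromy has trace at least 2. All these exceptions occur. This settles the hydrodynamical Seifert conjecture without any analyticity assumption. On a rational homology sphere, a steady Euler flow without zeros has either two or infinitely many closed streamlines. Both results follow from a smooth version of Arnold's structure theorem.

## 1. Introduction

All objects are $C^\infty$. Throughout, $M$ is a compact connected oriented 3-manifold, possibly with boundary, and $\mu$ is a volume form. A vector field $X$ tangent to $\partial M$ is a *steady Euler flow* if, for some metric $g$ and some function $B$ (the Bernoulli function),

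$$i_Xd\alpha=-dB,\qquad d\omega=0,\qquad\text{where }\ \alpha=g(X,\cdot),\quad \omega=i_X\mu. \tag{1}$$

These are the equations $X\times\operatorname{curl}X=\nabla B$, $\operatorname{div}X=0$. They also describe magnetohydrostatic equilibria. The flow is *nonsingular* if $X$ has no zeros, and *Beltrami* if $B$ is constant. A *closed streamline* is the image of a nonconstant periodic orbit. Every 1-form $\alpha$ with $\alpha(X)>0$ equals $g(X,\cdot)$ for a metric with volume form $\mu$ [PRT], so we work directly with $\alpha$.

### Previous results

The hydrodynamical Seifert conjecture, going back to Etnyre and Ghrist [EG1], asserts that nonsingular steady Euler flows on $S^3$ have closed streamlines. The same question is asked on every closed 3-manifold that is not a torus bundle. Closed streamlines were known to exist in the following cases:

* for real-analytic flows on $S^3$ and on solid tori (Etnyre–Ghrist [EG1, EG2]);
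* for Beltrami flows on closed manifolds other than torus bundles (Hutchings–Taubes [HT]; see also Rechtman [R1]);
* for flows with real-analytic $B$ on those manifolds (Cieliebak–Volkov [CV2]).

Cardona and Rechtman [CR] classified the Beltrami flows without closed streamlines and, under a nondegeneracy assumption, those with finitely many.

Smooth Euler flows need not be Beltrami for any metric [CV2]. Peralta-Salas, Rechtman and Torres de Lizaur [PRT] characterized them homologically and showed that a counterexample cannot be built with plugs.

The smooth statement for closed manifolds other than torus bundles was announced in the 2010 preprint [R2]. The later literature does not treat it as established: [To] calls the question "completely open", and the survey [HR] records the analytic and Beltrami cases. We use nothing from [R2].

### New results

**Theorem A.** *$M$ carries a nonsingular steady Euler flow without closed streamlines, for some metric, if and only if $M$ is $T^2\times[0,1]$ or a torus bundle over the circle whose monodromy has trace at least $2$.*

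In particular, every smooth steady Euler flow on a Riemannian $S^3$ has a zero or a closed streamline. The same holds in every smooth bounded domain of $\mathbb R^3$ whose closure is not diffeomorphic to $T^2\times[0,1]$.

**Theorem B.** *Suppose that $M$ is a rational homology sphere, or embeds in one. Let $X$ be a nonsingular steady Euler flow with $dB\ne0$ at every point of $\partial M$. If $X$ has only finitely many closed streamlines, then one of the following holds.*

1. *$M$ is $S^3$ or a lens space, and there are exactly two closed streamlines. They are the cores of a genus-one Heegaard splitting.*
2. *$M$ is a solid torus, and there is exactly one closed streamline, a core.*
3. *$M\cong T^2\times[0,1]$, and there is none.*

No nondegeneracy is assumed. On $S^3$, the closed streamlines either form a Hopf link or are infinite in number. By contrast, every closed oriented 3-manifold carries a smooth nonsingular volume-preserving flow with finitely many closed orbits [Ku].

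To state the structure theorem we need some terms.

* A *block* is a compact connected 3-dimensional submanifold $N\subset M$ with $X$ tangent to $\partial N$.
* A block is *elementary* if it carries a 1-form $\lambda$ with
$$\lambda(X)>0,\qquad d\lambda=c\,\omega\quad\text{for a constant }c. \tag{2}$$
If $c\neq0$, then $\lambda$ is a contact form with Reeb field $X/\lambda(X)$. If $c=0$, then $X|_N$ has a global cross-section.
* An invariant torus is *linear* if it is the slice $r=0$ of a neighbourhood $T^2\times(-\delta,\delta)$ in which
$$\omega=dr\wedge\big(h_1(r)\,d\theta_1+h_2(r)\,d\theta_2\big). \tag{3}$$
For a torus in $\partial M$ the neighbourhood is one-sided.
* An *elementary decomposition* is a finite, possibly empty, family of disjoint linear tori in the interior of $M$ that cuts $M$ into elementary blocks.

**Theorem C.** *Let $X$ be a nonsingular steady Euler flow with no closed streamline in $\partial M$. Suppose that each level set of $B$ either has zero volume or contains at most countably many closed streamlines. Then $X$ has an elementary decomposition.*

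There is a converse, which characterizes Euler flows geometrically.

**Theorem D.** *Let $M$ be closed. Let $X$ be a nonsingular $\mu$-preserving field with at most countably many closed orbits.*

(a) *$X$ has an elementary decomposition if and only if, for some function $h>0$, the field $hX$ is a steady Euler flow with respect to $\mu/h$.*

(b) *Suppose that every embedded torus separates $M$, as happens when $H^1(M;\mathbb R)=0$. Then $X$ is a steady Euler flow for some metric if and only if it is a Beltrami flow for some metric.*

### Method

The difficulty is that a critical level of $B$ can be very irregular and can have positive volume. On its critical points, $\operatorname{curl}X=fX$ for a function $f$. In §3 we approximate $f$ there by smooth first integrals. In §4 we use them to build closed 2-forms that are small in $L^4$. Their primitives are uniformly small, so subtracting them from $\alpha$ preserves $\alpha(X)>0$. No stratification of the level sets is needed.

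For Beltrami flows, cutting along levels of $f$ and collapsing the boundary tori is due to [HT]. Making $f$ locally constant by correcting the 1-form is due to [CV1]. We use both ideas.

## 2. The commuting flows

In §§2–4, $X$ is a nonsingular solution of (1) with no closed streamline in $\partial M$.

**Lemma 2.1.** *Let $\Sigma\subset M$ be a closed connected embedded surface, not assumed invariant. Let $A\subset\Sigma$ be nonempty, compact, $X$-invariant and free of closed streamlines. Then $A=\Sigma$, and $\Sigma$ is a torus.*

*Proof.* Project $X|_\Sigma$ orthogonally to $T\Sigma$. The resulting smooth field equals $X$ on $A$, because streamlines through $A$ lie in $\Sigma$. So $A$ contains a minimal set of a smooth flow on $\Sigma$. By Schwartz's theorem [Sc], such a set is a fixed point, a periodic orbit, or all of $\Sigma$, which is then a torus. The first two cases are excluded. ∎

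In particular, each component of $\partial M$ is a minimal set of $X$.

Define the vorticity $Y$ by $i_Y\mu=d\alpha$. Then $i_Xi_Y\mu=-dB$. Hence $X(B)=Y(B)=0$, and
$$C=\{dB=0\}$$
is the set where $Y$ is a multiple of $X$. By minimality, $B$ is constant on each boundary component, so $Y$ is tangent to $\partial M$.

Also $i_{[X,Y]}\mu=L_Xd\alpha=0$. Thus $X$ and $Y$ generate an action $\Phi$ of $\mathbb R^2$. It preserves $X,Y,\mu,\omega,B$ and $C$. Put
$$f=\alpha(Y)/\alpha(X).$$
This function is smooth on $M$, and
$$Y=fX,\qquad d\alpha=f\omega\qquad\text{at the points of }C. \tag{4}$$
So $f|_C$ is invariant. Each boundary component is either disjoint from $C$ or contained in it. In the second case $f$ is constant on it.

The $\Phi$-orbits outside $C$ are the components of the surfaces $B^{-1}(b)\setminus C$. Each is a quotient of $\mathbb R^2$ by a discrete subgroup, hence a *plane*, a *cylinder* or a torus. We call these tori *regular*.

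An *Arnold torus* is either a regular torus or a compact component of one of the surfaces
$$\{f=t,\ df\neq0\}\cap\operatorname{int}(C\setminus\partial M).$$
The latter components are tori because they are orientable and tangent to $X$. Any two Arnold tori are equal or disjoint.

**Lemma 2.2.** *Every Arnold torus is linear, with coordinates (3) whose slices are Arnold tori.*

*Proof.* For a regular torus, let $r=B-b$ and consider the pair $X,Y$.

For a torus of the second kind, let $r=f-t$. Consider $R=X/\alpha(X)$ and the field $Z$ defined by $\alpha(Z)=0$ and $i_Z\omega=dr$. By (4), $R$ preserves $\alpha,\omega$ and $r$ near the torus, so it commutes with $Z$. Moreover $Z(r)=0$ and $L_Z\omega=0$.

In both cases we have two independent commuting fields preserving $r$ and $\omega$. The Arnold–Liouville construction [AK] gives coordinates $(\theta,r)$ in which they act transitively by translations on each slice. Since $\omega$ vanishes on the slices, $\omega=dr\wedge(h_1d\theta_1+h_2d\theta_2)$. Invariance shows that $h_1$ and $h_2$ depend only on $r$. ∎

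Let $K$ be a connected component of a level set $B^{-1}(b)$. By Sard's theorem, choose $\delta_n\downarrow0$ so that $b\pm\delta_n$ are regular values of $B$ outside $B(\partial M)$. Let $U_n$ be the component of $B^{-1}[b-\delta_n,b+\delta_n]$ containing $K$. It is a block and a neighbourhood of $K$. Its boundary consists of regular tori and components of $\partial M$. A decreasing intersection of compact connected sets is connected, so
$$\bigcap_nU_n=K. \tag{5}$$

If $K\cap C=\emptyset$, then $K$ is a regular torus. Otherwise we call $K$ *singular* and write $K_0=K\cap C$. A regular torus is open and closed in its level set, so a singular $K$ contains none. Hence $K\setminus K_0$ is a union of planes and cylinders. They are open in $K$ and lie in the interior of $M$. Being a smooth surface, $K\setminus K_0$ has zero volume.

## 3. Singular level sets

### Levels containing a cylinder

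**Proposition 3.1.** *Let $K$ be singular, and suppose that $K_0$ contains at most countably many closed streamlines. If $K$ contains a cylinder orbit, then $K_0$ is a union of closed streamlines. In particular, $K$ has zero volume.*

*Proof.* Let $v\in\mathbb R^2\setminus\{0\}$ be such that $\Phi_v$ fixes the cylinder pointwise. Define
$$P=\{x\in K:\ \text{there are }x_k\to x\text{ and }v_k\to v\text{ with }x_k\notin C,\ \Phi_{v_k}(x_k)=x_k\}.$$
The points $x_k$ need not lie in $K$. The set $P$ is compact, $\Phi$-invariant and fixed pointwise by $\Phi_v$. It contains the given cylinder.

*Step 1: $P\cap C$ is a union of closed streamlines.*

Let $V$ and $V_k$ be the linear combinations of $X,Y$ with coefficient vectors $v$ and $v_k$. Take $x\in P\cap C$. If $V(x)\ne0$, then by (4) the field $V$ is a nonzero constant multiple of $X$ along the streamline of $x$. Since $\Phi_v(x)=x$, this streamline is closed.

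It remains to treat the compact invariant set $E=P\cap\{V=0\}$. For $x\in E$, the 1-periodic curves $\gamma_k(s)=\Phi_{sv_k}(x_k)$ converge uniformly to $x$. In a chart, for large $k$, their velocities $w_k=\gamma_k'$ are nonzero, have mean zero, and satisfy
$$w_k'=DV_k(\gamma_k)\,w_k.$$
Divide by $|w_k(0)|$ and pass to a subsequence. The limit is a nonzero 1-periodic solution of $w'=DV(x)w$ with mean zero. Its Fourier series shows that $DV(x)$ has eigenvalues $\pm2\pi i m$ for an integer $m\neq0$.

So $DV(x)$ has rank at least two, and the zeros of $V$ near $x$ lie on a smooth curve. The streamline of $x$ lies in $E$. Hence, near $x$, the set $E$ is exactly an arc of this streamline. Thus $E$ is a compact 1-manifold without boundary tangent to $X$, that is, a union of closed streamlines.

*Step 2: propagation along nearby tori.*

If $k$ interior regular tori have connected complement in $M$, then $k\le b_1(M)$. Choose a maximal such family and let $M_0$ be its complement. Then $M_0$ is connected and contains $K$. Every other interior regular torus separates $M_0$, and its two sides lie in different components.

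Let $D$ be a component of $M_0\setminus K$ whose closure contains a point $x\in P\setminus C$. We claim that
$$\overline D\cap K\subset P. \tag{6}$$

Near $x$, the set $K$ is a smooth disc cutting a small ball into two halves. At least one half lies in $D$. Choose a short smooth arc $\tau:(-\delta,\delta)\to M_0$ with
$$\tau(0)=x,\qquad \tau((0,\delta))\subset D,\qquad B(\tau(t))=b\pm t$$
for a fixed sign.

The map $(u,t)\mapsto\Phi_u(\tau(t))$ is a local diffeomorphism at the origin. Since $\Phi_v$ fixes $x$ and preserves $B$, we have $\Phi_v(\tau(t))=\Phi_{u(t)}(\tau(t))$ for small $t$, where $u(t)\to0$ as $t\to0$.

Choose $t_k\downarrow0$ such that $B(\tau(t_k))$ is a regular value. The orbit $T_k$ of $\tau(t_k)$ is an interior regular torus. It is fixed pointwise by $\Phi_{v_k}$, where $v_k=v-u(t_k)\to v$. For each $n$, connectedness of $T_k\cup\tau([0,t_k])$ gives $T_k\subset U_n$ for large $k$. By (5), the tori $T_k$ eventually miss any given compact set disjoint from $K$.

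Now let $y\in\overline D\cap K$, and let $O\subset M_0$ be a connected open neighbourhood of $y$. Join $\tau(\delta/2)$ to a point of $O\cap D$ by a path in $D$. For large $k$, the torus $T_k$ lies in $M_0$ and misses both this path and $K$. The arc $\tau([0,\delta/2])$ crosses $T_k$ exactly once, transversally. So $T_k$ separates the path from $K$ in $M_0$.

The set $O$ meets both the path and $K$, so it meets $T_k$. Therefore $\operatorname{dist}(y,T_k)\to0$, and $y\in P$. This proves (6).

*Step 3: conclusion.*

Let $W$ be the union of $P\setminus C$ and all the components $D$ considered in Step 2. It is nonempty and disjoint from $K_0$. It is open, because near a point of $P\setminus C$ it contains the disc and both half-balls.

Let $y\in M_0\cap(\overline W\setminus W)$. The components of $M_0\setminus K$ are open, so $y\in K$. The point $y$ is a limit of points of $P$, or of points $y_j$ in components $D$ as above. In the second case, a short path from $y_j$ to $y$ first meets $K$ at a point of $P$, by (6). In both cases $y\in P$, since $P$ is closed. As $y\notin W$, we get $y\in P\cap C$.

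Thus $W$ is open and closed in $M_0\setminus(P\cap C)$. By Step 1 and the hypothesis, $P\cap C$ is a countable union of circles in the interior of $M$. It therefore has topological dimension at most one, and cannot disconnect a connected 3-manifold [HW, Chapters III and IV]. So $W=M_0\setminus(P\cap C)$. Since $W$ misses $K_0$, we conclude that $K_0=P\cap C$. ∎

### Approximation by first integrals

Fix a singular $K$. A *tube* is an embedded $T^2\times[0,1]\subset K$ whose slices are Arnold tori. Let $\mathcal A$ be the vector space of germs along $K$ of smooth functions $F$ such that $X(F)=0$ and $F$ is locally constant outside a finite union of tubes.

**Proposition 3.2.** *Suppose that $K$ has zero volume or contains at most countably many closed streamlines. Then*
$$\inf_{F\in\mathcal A}\int_{K_0}|f-F|^4\,\mu=0.$$

*Proof.* If $K$ has zero volume, take $F=0$. Otherwise, by Proposition 3.1, every orbit in $K\setminus K_0$ is a plane. We show that $f|_{K_0}$ is then a uniform limit of restrictions of elements of $\mathcal A$.

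Every boundary component meeting $K$ lies in $K_0$, and $f$ is constant on it. Multiplying $f$ by a cutoff, we obtain a smooth function $\hat f$ that equals $f$ near $K$ and is locally constant on $\partial M$.

Call a compact interval $J$ of positive length *good* if every component of $\hat f^{-1}(J)$ is a tube or is disjoint from $K_0$, and $J$ consists of regular values of $\hat f$ outside $\hat f(\partial M)$.

*Step 1: every nonempty open interval contains a good interval.*

By Sard's theorem, it contains a compact interval $J_0$ of regular values outside $\hat f(\partial M)$. Then
$$\hat f^{-1}(J_0)\cong\bigsqcup_{i=1}^m\Sigma_i\times J_0,$$
where the $\Sigma_i$ are closed connected surfaces and $\hat f$ is the second coordinate. The sets
$$A_i=\{t\in J_0:(\Sigma_i\times\{t\})\cap K_0\neq\emptyset\}$$
are closed, so their boundaries are nowhere dense. Choose a subinterval $J$ such that, for each $i$, either $J\cap A_i=\emptyset$ or $J\subset A_i$.

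Suppose $J\subset A_i$ and $t\in J$. The set $(\Sigma_i\times\{t\})\cap K_0$ is nonempty and compact. It is $X$-invariant, because $f|_{K_0}$ is invariant. For all but countably many $t$ it contains no closed streamline. For these $t$, Lemma 2.1 shows that $\Sigma_i\times\{t\}$ is a torus contained in $K_0$.

Since $K_0$ is closed, $\Sigma_i\times J\subset K_0$. Any smaller compact interval in the interior of $J$ is therefore good.

*Step 2: a staircase approximation.*

Given $\varepsilon>0$, Step 1 provides a smooth function $\varphi$ with $|\varphi(t)-t|<\varepsilon$ on $\hat f(M)$, whose derivative is supported in finitely many good intervals. Put $G=\varphi\circ\hat f$. Then $|G-f|<\varepsilon$ on $K_0$, and
$$\operatorname{supp}dG\subset Q\cup Q'.$$
Here $Q$ is a finite union of tubes, and $Q'$ is compact and disjoint from $K_0$. The tubes lie in the interior of $K_0$, so $X(G)=0$ near $Q$.

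*Step 3: removing $Q'$.*

The set $Q'\cap K$ is a compact subset of the surface $K\setminus K_0$. It therefore meets finitely many planes, each in a compact set. In each of these planes choose a closed disc $\Delta_j$ containing that compact set in its interior.

The circle $\partial\Delta_j$ is connected and misses $Q\cup Q'$. So $G$ equals a constant $G_j$ on a neighbourhood of $\partial\Delta_j$ in $M$. Define
$$F=G_j\ \text{ near }\Delta_j,\qquad F=G\ \text{ near }K\setminus\bigcup_j\operatorname{int}\Delta_j.$$
These compact sets cover $K$, and the definitions agree near their intersections. They therefore define a smooth germ along $K$. The last set misses $Q'$, so this germ is locally constant outside $Q$. Hence $F\in\mathcal A$, and $F=G$ on $K_0$. ∎

## 4. Proof of the structure theorem

We use two standard facts about smooth forms on $M$.

* The map $\sigma\mapsto[\sigma]\in H^2(M;\mathbb R)$ is continuous on closed 2-forms for the $L^4$ norm. Indeed, by Poincaré–Lefschetz duality, $[\sigma]$ is determined by integrating $\sigma$ against finitely many fixed 1-forms.
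* Every exact 2-form $\sigma$ has a smooth primitive $\beta$ with
$$\|\beta\|_{C^0}\le c_M\|\sigma\|_{L^4}. \tag{7}$$
This follows from the $W^{1,4}$ estimate for the Hodge–Morrey primitive [Sz] and the embedding $W^{1,4}\subset C^0$ in dimension three.

**Proposition 4.1.** *Under the hypothesis of Proposition 3.2, there are $F\in\mathcal A$ and a 1-form $\lambda$ on $M$ such that $\lambda(X)>0$ on $M$ and $d\lambda=F\omega$ near $K$.*

*Proof.* Let $\mathcal V$ be the vector space of closed 2-forms on $M$ that equal $F\omega$ near $K$ for some $F\in\mathcal A$.

Choose $\psi_n:\mathbb R\to[0,1]$ supported in $(b-\delta_n,b+\delta_n)$ and equal to $1$ near $b$. Put $\chi_n=\psi_n(B)$ on $U_n$ and $\chi_n=0$ elsewhere. For $F\in\mathcal A$ and large $n$, the form
$$\sigma_{n,F}=\chi_n\,(d\alpha-F\omega)=i_{\chi_n(Y-FX)}\mu$$
is smooth on $M$. It is closed, because $X$ and $Y$ preserve $\mu$ and $X(\chi_n)=Y(\chi_n)=X(F)=0$. Hence it lies in the affine space $d\alpha+\mathcal V$.

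By (5), (4) and the fact that $K\setminus K_0$ has zero volume,
$$\limsup_{n\to\infty}\|\sigma_{n,F}\|_{L^4}^4\le\int_K|d\alpha-F\omega|^4\mu=\int_{K_0}|f-F|^4|\omega|^4\mu.$$
By Proposition 3.2, there is a sequence $\sigma_j\in d\alpha+\mathcal V$ tending to $0$ in $L^4$.

Let $H\subset H^2(M;\mathbb R)$ be the image of $\mathcal V$, and fix a linear section $s:H\to\mathcal V$. Since $d\alpha$ is exact, $[\sigma_j]\in H$. Since $[\sigma_j]\to0$ and $H$ is finite-dimensional, $s[\sigma_j]\to0$ in $L^4$.

The forms $\sigma_j-s[\sigma_j]$ are thus exact, lie in $d\alpha+\mathcal V$, and tend to $0$ in $L^4$. By (7), they have primitives $\beta_j$ tending uniformly to $0$. For large $j$, the form $\lambda=\alpha-\beta_j$ satisfies $\lambda(X)>0$ and $d\lambda\in\mathcal V$. ∎

**Proof of Theorem C.** We first show that every $x\in M$ has a neighbourhood that is an elementary block bounded by Arnold tori and components of $\partial M$.

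If $x$ lies on an Arnold torus, take a thin closed neighbourhood as in Lemma 2.2. A suitable 1-form with constant coefficients satisfies (2) there, with $c=0$.

Otherwise the level component $K$ through $x$ is singular. Take $\lambda$ and $F$ from Proposition 4.1. For large $n$, we have $d\lambda=F\omega$ on $U_n$, and $F$ is locally constant on $U_n$ outside finitely many tubes. None of them contains $x$. Remove them from $U_n$ and take the closure of the component containing $x$. This is a block of the required kind, since $F$ is constant on it.

By compactness, the interiors relative to $M$ of finitely many such blocks cover $M$. Their boundary components in the interior of $M$ form a finite family of disjoint Arnold tori. Add a nearby parallel slice for each torus, so that no complementary component lies on both sides of one torus.

The closures of the complementary components are then blocks. Each component meets the interior of some covering block and misses its frontier, so it is contained in that block. Hence all these blocks are elementary. ∎

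## 5. Flows without closed streamlines

We use three results from contact topology.

**(E)** On a closed oriented 3-manifold, a cooriented plane field that is a positive contact structure near a closed set is homotopic, relative to that set, to a contact structure ([El]; see [BEM, Theorem 1.1]).

**(N)** Given a contact form $\lambda$ on a closed manifold and an open set $U$, there is a function $u>0$, equal to $1$ outside $U$, such that every periodic Reeb orbit of $u\lambda$ meeting $U$ is nondegenerate [ABW, Appendix A].

**(S)** A nondegenerate Reeb field on a closed 3-manifold admits finitely many compact immersed surfaces with the following properties. Their boundaries lie on closed orbits, their interiors are embedded and transverse to the field, and their union meets every orbit [CDR, Theorem 1.1 and §3].

The next lemma does not require the boundary tori to be linear. This matters for the components of $\partial M$.

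**Lemma 5.1.** *An elementary block $N$ without closed streamlines carries a closed 1-form that is positive on $X$.*

*Proof.* We may assume $c\ne0$ in (2). We first extend $(N,\lambda)$ to a closed contact manifold $\widehat N$. If $N$ is closed, there is nothing to do.

Otherwise let $\widehat N$ be the double of $N$, oriented compatibly with $\lambda\wedge d\lambda$. Extend $\lambda$ as a contact form to a slightly larger copy of $N$. The double is parallelizable and retracts onto this copy, so $\ker\lambda$ extends from a neighbourhood of $N$ to a cooriented plane field on $\widehat N$. By (E), $\lambda$ extends to a contact form on $\widehat N$.

The set $N$ is invariant under the Reeb flow and contains no closed orbit. Applying (N) to $\widehat N\setminus N$, we make the contact form nondegenerate without changing it on $N$.

The surfaces given by (S) have boundaries disjoint from $N$. Their intersections $S_i$ with $N$ are compact embedded surfaces transverse to $X$, with $\partial S_i\subset\partial N$. Together they meet every streamline in $N$.

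The flow $\phi_t$ of $X$ identifies $S_i\times(-\epsilon,\epsilon)$ with an open subset of $N$. On it take the closed form $\psi(t)\,dt$, where $\psi\ge0$ is compactly supported and $\psi(0)>0$. Extend these forms by zero and let $\beta$ be their sum. Then $\beta(X)\geq0$, with strict inequality somewhere on every streamline. By compactness, the closed form $\int_{-L}^L\phi_t^*\beta\,dt$ is positive on $X$ for large $L$. ∎

**Proof of Theorem A: necessity.** Suppose that $X$ is nonsingular and has no closed streamline. Theorem C gives an elementary decomposition. Let $N$ be one of its blocks.

Following Tischler [Ti], approximate the form of Lemma 5.1 by a closed form with rational periods. This gives a fibration $N\to S^1$ whose fibres are transverse to $X$. A component $S$ of a fibre is a global cross-section.

The return map $\Psi:S\to S$ preserves the area form $\omega|_S$ and has no periodic point. By Fuller's theorem [Fu], a homeomorphism of a compact polyhedron with nonzero Euler characteristic has a periodic point. So $S$ is a torus or an annulus. Also, the Lefschetz number of $\Psi$ vanishes.

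If $S$ is a torus, then $N=M$ and $2-\operatorname{tr}(\Psi_*|H_1(S))=0$. Thus $M$ is a torus bundle with monodromy of trace $2$.

If $S$ is an annulus, then $\Psi$ acts trivially on $H_1(S)$. It preserves orientation, so it preserves each boundary circle, and $N\cong T^2\times[0,1]$. By the Poincaré–Birkhoff theorem, a lift of $\Psi$ has the same rotation number on the two boundary circles. Hence the flows on the two boundary tori of $N$ have the same asymptotic direction, viewed as a ray in $H_1(N;\mathbb R)$.

So unless we are in the first case, all blocks are copies of $T^2\times[0,1]$, glued in a chain or a cycle. A chain gives $M\cong T^2\times[0,1]$. A cycle gives a torus bundle whose monodromy in $SL_2(\mathbb Z)$ preserves a ray. Its eigenvalues are then $\kappa$ and $\kappa^{-1}$ with $\kappa>0$, so its trace is at least $2$.

**Sufficiency.** By Moser's theorem, the choice of volume form is immaterial. On $T^2\times[0,1]$, take a constant field of irrational slope.

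A matrix of trace $2$ is conjugate to $\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$. Suspend the map $(x,y)\mapsto(x+ny,y+\vartheta)$ with $\vartheta$ irrational, and let $\alpha$ be the pullback of the angular form on the base circle.

Now let $A\in SL_2(\mathbb Z)$ have trace greater than $2$. Choose linear coordinates with $A(u,s)=(\kappa u,\kappa^{-1}s)$ and $\kappa>1$. On
$$M=(T^2\times\mathbb R)/\big((z,r)\sim(Az,r+1)\big)$$
put
$$X=\kappa^ra(r)\,\partial_u,\qquad\alpha=\kappa^{-r}p(r)\,du,\qquad\mu=du\wedge ds\wedge dr,$$
where $a$ and $p$ are positive and 1-periodic. Then $X$ preserves $\mu$, $\alpha(X)>0$, and
$$i_Xd\alpha=-a\,(p'-p\log\kappa)\,dr.$$
Choose $p$ so that $p'-p\log\kappa$ takes both signs. Then choose $a$ with $\int_0^1a\,(p'-p\log\kappa)\,dr=0$. Now (1) holds. There is no closed streamline, because $\partial_u$ has irrational slope. ∎

**Remark 5.2.** The last flow is not Beltrami for any metric. Suppose $i_Xd\beta=0$ and $\beta(X)>0$. Then $m(r)=\int_{T^2\times\{r\}}\beta(\partial_u)\,du\,ds$ is a positive constant. But the gluing gives $m(r)=\kappa\,m(r+1)$, a contradiction.

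So the topological hypothesis in Theorem D(b) cannot be dropped. Since $a$ and $p$ can be analytic, these bundles must also be excepted from the stabilization statement [CV2, Theorem 1.1]. The corollary on closed orbits in that paper is unaffected.

## 6. Proofs of Theorems B and D

Suppose that $X$ has at most countably many closed orbits. Near a linear torus, the slope of $(h_1,h_2)$ in (3) is never rational, since otherwise a whole slice would consist of closed orbits. The slope is therefore constant and irrational.

After reparametrizing $r$, we have $\omega=dr\wedge\eta$ for a constant 1-form $\eta$ on $T^2$. The field $X$ is a positive multiple of a constant field $e$ of irrational slope, with $\eta(e)=0$. Fix a constant 1-form $\nu$ on $T^2$ with $\nu(e)=1$.

**Lemma 6.1.** *Let $T$ be a linear boundary torus of an elementary block. We can change $\lambda$ in an arbitrarily small collar of $T$, preserving (2), so that near $T$*
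$$\lambda=p\,\nu+(q+cr)\,\eta \tag{8}$$
*with constants $p>0$ and $q$.*

*Proof.* On the collar, $\lambda-cr\eta$ is closed, so it equals $p\nu+q\eta+du$ for some function $u$. Then $\lambda(e)=p+e(u)>0$. Averaging over a slice gives $p>0$.

Replace $u$ by $\chi(r)u$, where $0\le\chi\le1$, $\chi=0$ near $T$, and $\chi=1$ near the other end of the collar. This leaves $d\lambda$ unchanged. The new form takes the value $(1-\chi)p+\chi\lambda(e)>0$ on $e$. ∎

We also use the following result.

**(T)** Suppose that a contact form on a closed connected 3-manifold has finitely many simple closed Reeb orbits, and that its contact structure has torsion first Chern class. Then there are exactly two such orbits [CHHL2]. They are nondegenerate and elliptic [CHHL1]. Consequently the manifold is $S^3$ or a lens space, and the orbits are the cores of a genus-one Heegaard splitting [HT, Theorem 1.2].

**Proof of Theorem B.** Let $M\subset\widehat M$, where $\widehat M$ is a rational homology sphere.

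The function $B$ is locally constant on $\partial M$. Otherwise the regular levels of $B|_{\partial M}$ would give infinitely many closed streamlines. Since $dB\ne0$ there, $X$ and $Y$ act transitively on each boundary component. If one streamline in such a component were closed, all would be.

So Theorem C applies, and the components of $\partial M$ are regular tori. By Lemma 2.2, all boundary tori of all blocks are linear. Fix a block $N$.

*The block is contact.* The map $H_2(N;\mathbb R)\to H_2(N,\partial N;\mathbb R)$ factors through $H_2(\widehat M;\mathbb R)=0$. So $H_2(N;\mathbb R)$ is generated by the boundary tori, on which $\omega$ vanishes. Hence $\omega|_N$ is exact. Adding a small multiple of a primitive to $\lambda$, we may assume $c\neq0$.

*Filling a boundary torus.* We follow [HT]. Arrange (8), with $r$ increasing outwards, and extend $\lambda$ by the same formula to $0\le r\le r_1$. The extension is a contact form with Reeb field $e/p$.

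As $r_1>0$ varies, the kernel of $p\nu+(q+cr_1)\eta$ sweeps out an interval of slopes. Choose $r_1$ for which this slope is rational. Then choose integral coordinates on $T^2$ in which this form is $\ell\,d\theta_1$, with $\ell\neq0$. Write $\eta=\eta_1d\theta_1+\eta_2d\theta_2$. By irrationality, $\eta_2\neq0$. With $\rho^2=r_1-r$,
$$\lambda=(\ell-c\eta_1\rho^2)\,d\theta_1-c\eta_2\rho^2\,d\theta_2.$$
Regard $(\rho,2\pi\theta_2)$ as polar coordinates on a disc. Then $\lambda$ is a smooth contact form on a solid torus attached to $N$. The only closed Reeb orbit in this solid torus is its core.

*Choosing the slopes.* A boundary torus of $N$ separates $\widehat M$. By Mayer–Vietoris and duality, the side containing $N$ has one-dimensional rational first homology, generated by the torus. So all Dehn fillings of that side except one are rational homology spheres.

Infinitely many slopes are available above. Filling the boundary tori one at a time, we therefore obtain a contact rational homology sphere $\widehat N$. Its closed Reeb orbits are the closed streamlines in $N$ and one core for each component of $\partial N$.

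*Conclusion.* Apply (T) to $\widehat N$. The block $N$ is obtained by removing tubular neighbourhoods of zero, one or two of the Heegaard cores. So $N$ satisfies alternative 1, 2 or 3 of the theorem, respectively.

Each block thus has at most two boundary components, and each cutting torus separates $M$. Hence the blocks form a chain. Their union again satisfies one of the three alternatives. ∎

**Proof of Theorem D.** Replacing $(X,\mu)$ by $(hX,\mu/h)$ changes neither $\omega$ nor the notion of an elementary decomposition. So the "if" part of (a) follows from Theorem C.

Conversely, take an elementary decomposition and apply Lemma 6.1 to all blocks. On the two sides of a cutting torus the forms are
$$p_\pm\nu+(q_\pm+c_\pm r)\eta.$$
Join them across a thin neighbourhood of the torus by a form $p(r)\nu+q(r)\eta$ with $p(r)>0$. This gives a global form $\alpha$ with $\alpha(X)>0$. It satisfies $i_Xd\alpha=0$ outside these neighbourhoods, and
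$$i_ed\alpha=-p'(r)\,dr$$
inside them, where $p'$ has compact support.

For (a), choose each $p$ so that $p'$ takes both signs. Then choose $a(r)>0$ with $\int ap'\,dr=0$. Take $h>0$ such that $hX=a(r)e$ on these neighbourhoods. There, let $B$ be the compactly supported primitive of $ap'$, and put $B=0$ elsewhere. Then $i_{hX}d\alpha=-dB$, and $hX$ preserves $\mu/h$.

For (b), let $X$ be a steady Euler flow and decompose it by Theorem C. Every cutting torus separates, so the dual graph of the decomposition is a tree. We can therefore multiply the forms on the blocks by positive constants so that $p_-=p_+$ at every cutting torus. Taking each $p$ constant gives $i_Xd\alpha=0$ on all of $M$. So $X$ is Beltrami for a suitable metric. The reverse implication is immediate. ∎
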